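\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{thmm}{Theorem}
\renewcommand{\thethmm}{\Alph{thmm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\PP{{\mathbb P}}
\def\EE{{\mathbb E}}
\def\pX{{\partial X}}
\def\bP{{\mathbf P}}
\def\bF{{\mathbf F}}
\def\cS{{\mathcal S}}
\def\cV{{\mathcal V}}
\def\cN{{\mathcal N}}
\def\cJ{{\mathcal J}}
\def\cL{{\mathcal L}}
\def\cD{{\mathcal D}}
\def\Hess{\operatorname{Hess}}
\def\len{\operatorname{len}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\a{\alpha}
\def\b{\beta}
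\def\e{\epsilon}

\title[Volume asymptotics with exponential error term]
{Volume asymptotics with exponential error term in nonpositive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a closed rank one $C^\infty$ Riemannian manifold of nonpositive curvature, or more generally without focal points, and let $h$ be the topological entropy of its geodesic flow. We prove that the volume of the ball of radius $t$ about a point $x$ of the universal cover satisfies
\[b_t(x)=c(x)\frac{e^{ht}}{h}+O(e^{(h-\delta)t})\]
for some $\delta>0$. The same saving holds for spheres and for the orbit counting function. Nothing is assumed about the dimension, the pinching or the singular set. We deduce that the Margulis function $c$ is $C^\infty$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $M$ be a closed connected $C^\infty$ Riemannian manifold of dimension at least two, with universal cover $X$ and deck group $\Gamma$. Write $b_t(x)$ for the volume of the ball of radius $t$ about $x\in X$, and $h$ for the topological entropy of the geodesic flow. For negatively curved $M$, Margulis \cite{Mar} proved that
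\begin{equation}\label{e:mar}
b_t(x)\sim c(x)\frac{e^{ht}}{h}\qquad (t\to\infty),
\end{equation}
where $c$ is a positive continuous function, the \emph{Margulis function}.

For rank one manifolds of nonpositive curvature the flow need not be uniformly hyperbolic. In this setting Knieper \cite{Kn1} bounded $e^{-ht}b_t(x)$ above and below, and Link \cite{Link} obtained \eqref{e:mar} from her orbit counting theorem for CAT$(0)$ spaces; see also the preprint \cite{Gun}. Wu \cite{Wu1} gave a dynamical proof of \eqref{e:mar}, and extended it to rank one manifolds without focal points and to a class of manifolds without conjugate points (see also \cite{Wu2}). He also showed that $c$ is $C^1$ in nonpositive curvature. These proofs of \eqref{e:mar} use mixing without a rate, and give no error term.

More is known under uniform hyperbolicity. Pollicott and Sharp \cite{PS} obtained exponential error terms on negatively curved surfaces from the estimates of Dolgopyat \cite{Do}. In negative curvature of any dimension, Parkkonen and Paulin \cite{PP} derived exponential error terms from exponential mixing of the Bowen--Margulis measure. Such mixing was proved under pinching conditions in \cite{St1,GLP}, and by Stoyanov \cite{St2} for Gibbs measures that admit a Pesin set with exponentially small tails. A later preprint of Stoyanov announces the removal of this condition, so we claim no priority in strictly negative curvature. For smooth flows in dimension three, Tsujii and Zhang \cite{TZ} proved exponential mixing in the mixing Anosov case, and Li and Liu \cite{LL} proved rapid mixing for generic flows of positive entropy. We know of no earlier error term in \eqref{e:mar} for general rank one manifolds, even for surfaces.

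\subsection{Statement of main results}
Denote by $\phi^t$ the geodesic flow and by $c_v$ the geodesic with initial vector $v$. A unit vector $v$ is \emph{regular} if no nonzero perpendicular Jacobi field along $c_v$ is parallel, and $M$ has \emph{rank one} if a regular vector exists. The manifold has \emph{no focal points} if $|J(t)|^2$ has positive derivative for $t>0$ whenever $J\ne0$ is a Jacobi field with $J(0)=0$. This holds in nonpositive curvature. Let $s_t(x)$ be the volume of the sphere of radius $t$ about $x$.

\begin{thmm}\label{volume}
Let $M$ be a closed rank one manifold of nonpositive curvature, or more generally without focal points. There are $\delta,C>0$ and a positive function $c$ on $X$ such that, for all $x\in X$ and $t\ge1$,
\[\Big|b_t(x)-c(x)\frac{e^{ht}}h\Big|\le Ce^{(h-\delta)t},\qquad |s_t(x)-c(x)e^{ht}|\le Ce^{(h-\delta)t}.\]
\end{thmm}

This follows from the corresponding estimate for
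\[\cN_t(x,y):=\#\{\gamma\in\Gamma: d(x,\gamma y)\le t\}.\]

\begin{thmm}\label{orbit}
For $M$ as in Theorem \ref{volume}, there are $\delta,C>0$ and a positive function $c(\cdot,\cdot)$ on $X\times X$ such that, for all $x,y\in X$ and $t\ge 0$,
\[\Big|\cN_t(x,y)-c(x,y)\frac{e^{ht}}h\Big|\le Ce^{(h-\delta)t}.\]
\end{thmm}

Busemann functions in nonpositive curvature are in general only $C^2$. The error term lets us avoid them and improve the $C^1$ regularity obtained in \cite{Wu1}.

\begin{thmm}\label{function}
For $M$ as in Theorem \ref{volume}, the functions $c(x,y)$ and $c(x)$ are $C^\infty$.
\end{thmm}

\begin{remark}
The rank hypothesis is needed, since $b_t\asymp\sqrt t\,e^{t}$ in $\mathbb H^2\times\RR$. No positive $\delta$ in Theorem \ref{orbit} works for all closed hyperbolic surfaces, because small eigenvalues of the Laplacian contribute terms with exponent arbitrarily close to $h$. Our proof uses compactness and gives no numerical value of $\delta$.
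\end{remark}

We use the absence of focal points throughout, and leave open the following.

\begin{question}
Does Theorem \ref{volume} hold for the manifolds without conjugate points treated in \cite{Wu1,Wu2}?
\end{question}

Here is the plan. In Section 3 we write all but an exponentially small proportion of $\Gamma$ uniquely as words in a countable alphabet, with a prefix and a suffix. The construction adapts the nice sets of one-dimensional dynamics \cite{RL}, and the use of such a coding for counting follows Lalley \cite{La}. We then need cancellation in sums of $e^{i\lambda d}$ over words. This is obtained in Section 6 by a version of Dolgopyat's majorant method \cite{Do}.

The main work is to supply that method with nonintegrability at the scale $1/\lambda$. To a word $w$ we attach the mixed Hessian $K_w$ of $d(x,wy)$ on a fixed transversal. What is needed is that the $C^r$ norm of $K_w$ be comparable with its value on the geodesic being followed. Without pinching there is no such bound for all words. In Section 4 we show that when a word is extended on both sides, either the ratio of these two quantities tends to fall, or a bounded number of suitable letters makes it bounded. That high derivatives can overcome any fixed rate of distortion is an idea of Yomdin \cite{Yo}; polynomial approximation of the temporal distance is also central in \cite{TZ}. In Section 5 we deduce that, outside a set of exponentially small probability, a long word has a positive density of good subwords at any prescribed scale. Sections 7 and 8 complete the proofs.

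\section{Geometric and ergodic toolbox}
From now on $M$ is as in Theorem \ref{volume}. Unnumbered constants $C,c>0$ may change from line to line.

\subsection{Manifolds without focal points}
Let $d_z=d(\cdot,z)$, and let $V_z(x)$ be the unit vector at $x$ pointing to $z$. We use the following known facts.
\begin{enumerate}
\item[(F1)] Two points of $X$ are joined by a unique geodesic. The norm of a Jacobi field vanishing at $z$ is nondecreasing away from $z$, so $\Hess d_z\ge0$. As the curvature is bounded, $\Hess d_z\le\kappa_0$ at distance at least $1/2$ from $z$. Thus a perpendicular Jacobi field vanishing at $z$ satisfies $|J'|\le\kappa_0|J|$ there, and $|J'|$ at $z$ is at most $C$ times the value of $|J|$ at distance $1$.
\item[(F2)] A Jacobi field that is bounded on $\RR$ is parallel \cite{Es}.
\item[(F3)] The space $\overline X=X\cup\pX$ is compact in the cone topology, and $\Gamma$ acts on it by homeomorphisms. The maps $(x,z)\mapsto V_z(x)$, for $z\in\overline X\setminus\{x\}$, and $(v,t)\mapsto c_v(t)$, for $t\in[-\infty,\infty]$, are continuous. Sequences at bounded distance have the same limits in $\pX$ \cite{OS}, \cite[Section 2]{LWW}.
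\item[(F4)] The entropy $h$ is positive and equals the exponential growth rate of $b_t(x)$ \cite{FM}. The measure of maximal entropy is unique, hence ergodic. It has full support and gives full measure to the regular vectors \cite{Kn2,LWW,CKP}.
\end{enumerate}
We also use the interpolation inequality
\begin{equation}\label{e:interp}
\|f\|_{C^k}\le C_k\|f\|_{C^0}^{1/2}\|f\|_{C^{2k}}^{1/2}
\end{equation}
on a fixed compact convex domain with nonempty interior.

\subsection{Derivatives of the distance function}
\begin{lemma}\label{poly}
For every $k$ there is $C_k$ such that $|\nabla^kd|\le C_kd^{C_k}$ on the subset $\{d\ge1\}$ of $X\times X$.
\end{lemma}
\begin{proof}
By polarization and bounded geometry, it suffices to bound the derivatives of $d^2$ along a geodesic $\sigma\mapsto(x_\sigma,y_\sigma)$ of $X\times X$ with speed at most $1$. Let $c_\sigma:[0,1]\to X$ be the geodesic from $x_\sigma$ to $y_\sigma$. Put $Z_1=\partial_\sigma c$ and $Z_{k+1}=\nabla_\sigma Z_k$. We show by induction that $Z_k$ and $Z_k'$ are bounded by polynomials in $d=|\dot c|$.

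The field $Z_1$ is a sum of two Jacobi fields, each vanishing at one end, so $|Z_1|\le2$. For $k\ge2$, the field $Z_k$ vanishes at both ends. Differentiating the Jacobi equation gives
\[Z_k''+R(Z_k,\dot c)\dot c=Q_k,\]
where $Q_k$ is a universal polynomial in $\dot c$, the fields $Z_i,Z_i'$ with $i<k$, and covariant derivatives of the curvature. Let $U=A'A^{-1}$, where $A$ is the Jacobi tensor with $A(0)=0$ and $A'(0)=I$. Then $U$ solves the Riccati equation, and $U\ge0$ by (F1). The field $W=Z_k'-UZ_k$ satisfies $W'=-UW+Q_k$ and $W(0)=0$, so $|W|\le\sup|Q_k|$. Integrating $Z_k'=UZ_k+W$ backwards from $Z_k(1)=0$ gives $|Z_k|\le\sup|Q_k|$. For every $k\ge1$ the differential equation now bounds $Z_k''$, and hence $Z_k'$.

Finally, $d^2=|\dot c|^2$, and $\nabla_\sigma^k\dot c$ differs from $Z_k'$ by a polynomial of the same kind as $Q_k$.
\end{proof}

\subsection{Cones and a transversal}
By (F4) we may fix a regular vector $v_0\in S_oX$ whose orbit in $SM$ is dense in both time directions.

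\begin{lemma}\label{jacobi}
\begin{enumerate}
\item For every $\e>0$ there is $R_\e$ with the following property. If $v$ is close enough to $\pm v_0$ and $J$ is a perpendicular Jacobi field along $c_v$ with $|J|$ nonincreasing on $[0,R_\e]$, then $|J(R_\e)|\le\e|J(0)|$.
\item There is $c_*>0$ such that $\Hess(d_z+d_{z'})(e,e)\ge c_*$ at $x$, whenever $z,z'$ are far enough from $x$, the vectors $V_z(x),V_{z'}(x)$ are close enough to $-v_0,v_0$, and the unit vector $e$ is close enough to $v_0^\perp$.
\end{enumerate}
\end{lemma}
\begin{proof}
If (1) fails, a limit of normalized counterexamples is a perpendicular Jacobi field along $c_{\pm v_0}$ whose norm decreases to a positive limit. Translate it by times at which the orbit returns closer and closer to $\pm v_0$ modulo $\Gamma$. In the limit we get a nonzero perpendicular Jacobi field of constant norm along $c_{v_0}$. This contradicts (F2) and regularity.

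If (2) fails, take counterexamples along which the left side tends to $0$. Both Hessians lie between $0$ and $\kappa_0$, so each of them, applied to $e$, tends to $0$. Consider the perpendicular Jacobi fields that start at the perpendicular part of $e$ and vanish at $z$ and at $z'$ respectively. Their initial derivatives tend to $0$. So they converge to the two halves of one Jacobi field along $c_{v_0}$, with $|J|\le|J(0)|=1$. This gives the same contradiction.
\end{proof}

For $R$ large and $\b$ small, put
\begin{gather*}
\Omega_\b^\pm=\{z\in X: d(o,z)\ge R,\ \angle(V_z(o),\pm v_0)\le\b\},\\
B_\b=\exp_o\{e\perp v_0:|e|\le 10\b/c_*\}.
\end{gather*}
We identify $B_\b$ with a Euclidean disc by $\exp_o$.

\begin{lemma}\label{cross}
Given $\e>0$, the following hold if $R$ is large enough and then $\b$ is small enough. Let $z\in\Omega_\b^-$ and $z'\in\Omega_\b^+$.
\begin{enumerate}
\item The segment $[z,z']$ meets $B_\b$ in exactly one point $\chi(z,z')$, which lies in the concentric disc of half the radius. Its tangent vector there is within $C\b$ of $v_0$, with $C$ independent of $\e$ and $R$.
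\item The map $\chi$ is smooth, and extends continuously to the closures of the cones in $\overline X$. On these closures, $\chi(z,z')$ is the only $x\in B_\b$ with $V_z(x)=-V_{z'}(x)$.
\item Seen from $z$, the set $B_\b\cup\Omega_\b^+$ has angular diameter at most $\e\b$. The same holds for $B_\b\cup\Omega_\b^-$ seen from $z'$.
\end{enumerate}
\end{lemma}
\begin{proof}
By (F1), on $B_\b$ the fields $-V_z$ and $V_{z'}$ are within $C\b$ of $v_0$. Let $\varphi$ be the restriction of $d_z+d_{z'}$ to $B_\b$. Then $|D\varphi(0)|\le2\b$, and Lemma \ref{jacobi}(2) gives
\begin{equation}\label{e:convex}
D^2\varphi\ge c_*/2 .
\end{equation}
So $\varphi$ has a unique critical point, which is within $4\b/c_*$ of the center. At a critical point the unit vectors $V_z,V_{z'}$ have opposite tangential parts and lie on opposite sides of the disc, so they are opposite. This proves (1), and smoothness follows from the implicit function theorem.

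By \eqref{e:convex}, $|x-\chi(z,z')|\le C|V_z(x)+V_{z'}(x)|$ for all $x\in B_\b$. With (F3) this proves (2).

For (3), every direction in question is the direction of a point $x\in B_\b$, by (1). The derivative of $x\mapsto V_x(z)$ is given by the value at $z$ of $J'$, for a perpendicular Jacobi field $J$ vanishing at $z$. By (F1), and by Lemma \ref{jacobi}(1) applied along the ray from $x$ to $z$, this derivative is as small as we wish.
\end{proof}

\subsection{Segments avoiding an open set}
\begin{lemma}\label{avoid}
Let $\cV\subset SX$ be open and nonempty, $Q\subset X$ compact, and $R'>0$. There are $0<h'<h$ and $C$ with the following property. For $x,y\in Q$, at most $Ce^{h't}$ elements $\gamma$ with $d(x,\gamma y)\le t$ are such that the tangent vectors of $[x,\gamma y]$ avoid $\Gamma\cV$ at all points at distance at least $R'$ from both ends.
\end{lemma}
\begin{proof}
Fix a small $\e>0$. Let $E_n$ be an $(n,\e)$-separated set for $\phi^1$, of largest cardinality among the vectors of $SM$ that avoid the projection of $\cV$ during $[0,n]$. Orbits that stay close have lifts that stay close. So the number of our $\gamma$ with $n\le d(x,\gamma y)-2R'<n+1$ is at most $C\#E_n$.

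Misiurewicz's proof of the variational principle \cite[Theorem 8.6]{Wa} gives a limit of empirical measures of the $E_n$ whose entropy is at least $\limsup\frac1n\log\#E_n$. Its average over $\phi^{[0,1]}$ is flow invariant, has the same entropy, and vanishes on the projection of $\cV$. By (F4) this entropy is less than $h$.
\end{proof}

\section{A free semigroup of returns}
Put $\theta=e^{-2h-2}$. We take $R$ large and then $\a$ small, as required in this section, and write
\[\Omega^\pm=\Omega^\pm_{2\a},\qquad B=B_{2\a}.\]
The radius of $B$ is at most $1/8$. Put $\ell(\gamma)=d(o,\gamma o)$. Every statement below has a mirror image in which the two time directions are exchanged.

\subsection{Nice cones}
\begin{lemma}\label{overlap}
Let $\gamma\neq1$, $z\in\Omega^-\cap\gamma\Omega^-$ and $z'\in\Omega^+\cap\gamma\Omega^+$. Suppose that $[z,z']$ meets $B$ no later than $\gamma B$. Then the two crossing points are at least $R+1$ apart. Each of the sets $\gamma(B\cup\Omega^+)$ and $\gamma^{-1}(B\cup\Omega^-)$ lies at distance at least $R$ from $o$, and has angular diameter at most $\a/10$ seen from $o$.
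\end{lemma}
\begin{proof}
The tangent vectors at the crossing points are within $C\a$ of $v_0$ and $\gamma v_0$. Since $\Gamma$ is discrete and acts freely, and $v_0$ is not periodic modulo $\Gamma$, the first assertion holds for small $\a$. By (F1) it follows that $\gamma^{-1}o\in\Omega^-_{C_1\a}$ and $\gamma o\in\Omega^+_{C_1\a}$, with $C_1\ge2$ independent of $R$. Now apply Lemma \ref{cross} with $\b=C_1\a$ and $\e=1/(10C_1)$.
\end{proof}

A \emph{shadow} is a set $\gamma\Omega_\a^+$ with $\gamma^{-1}o\in\Omega_\a^-$. A \emph{chain} is a finite family of shadows whose intersection graph is connected.

\begin{lemma}\label{chain}
If $\gamma$ minimizes $\ell$ among the elements defining a chain, then the union of the chain lies in $\gamma\Omega^+$.
\end{lemma}
\begin{proof}
We use induction on the size of the chain. Remove $\gamma\Omega^+_\a$. Each remaining component lies in $\eta\Omega^+$, where $\eta$ is its shortest element, and contains a point $z'\in\gamma\Omega_\a^+$. The segment $[o,z']$ crosses $\gamma B$ and $\eta B$. By Lemma \ref{overlap} the crossing points are far apart, so $\gamma B$ comes first because $\ell(\gamma)\le\ell(\eta)$. By the same lemma, $\eta\Omega^+$ lies at distance at least $R$ from $\gamma o$ and is seen from there under an angle at most $\a/10$. As it contains $z'$, it lies in $\gamma\Omega^+$.
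\end{proof}

Let $\bF$ be the union of $\Omega^+_{\a/2}$ and all chains that meet it. Define $\bP$ by the mirror construction. Lemmas \ref{chain} and \ref{cross} give
\[\Omega^+_{\a/2}\subset\bF\subset\Omega^+_{3\a/5},\qquad \Omega^-_{\a/2}\subset\bP\subset\Omega^-_{3\a/5}.\]
By construction, a shadow that meets $\bF$ is contained in $\bF$.

\subsection{Cuts and words}
An element $\eta\in\Gamma$ is a \emph{cut} of $[z,z']$ if $z\in\eta\bP$ and $z'\in\eta\bF$. The segment then crosses $\eta B$. By Lemma \ref{overlap}, its cuts are finite in number and are totally ordered by their crossing points. Let $\cS$ be the set of $\gamma\ne 1$ such that some segment has the cuts $1$ and $\gamma$, in this order.

\begin{lemma}\label{nice}
The set $\cS$ is a semigroup disjoint from $\cS^{-1}$. Every $\gamma\in\cS$ satisfies
\[\gamma\bF\subset\bF,\quad\gamma^{-1}\bP\subset\bP,\quad \gamma(B\cup\Omega^+)\subset\Omega^+_\a,\quad\gamma^{-1}(B\cup\Omega^-)\subset\Omega^-_\a .\]
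\end{lemma}
\begin{proof}
The set $\gamma(B\cup\Omega^+)$ meets $\bF$, so Lemma \ref{overlap} gives the third inclusion. The fourth is its mirror image. In particular $\gamma\Omega_\a^+$ is a shadow meeting $\bF$, which gives the first inclusion, and likewise the second. Since $\Omega^+\cap\Omega^-=\emptyset$, we have $\cS\cap\cS^{-1}=\emptyset$. If $\gamma,\eta\in\cS$, then a segment from $\bP$ to $\gamma\eta\bF$ has the cuts $1,\gamma,\gamma\eta$ in this order, so $\gamma\eta\in\cS$.
\end{proof}

Let $A$ be the set of elements of $\cS$ that are not products of two elements of $\cS$. We call them \emph{letters}. For $x,y\in X$ put
\[\mathcal P_x=(\Gamma x\cap\bP)\setminus\cS^{-1}\bP,\qquad\mathcal Q_y=(\Gamma y\cap\bF)\setminus\cS\bF .\]

\begin{proposition}\label{coding}
The semigroup $\cS$ is free on $A$. Let $A^*=\cS\cup\{1\}$. The elements $\gamma$ for which $[x,\gamma y]$ has a cut are in bijection with the triples $(z,w,z')\in\mathcal P_x\times A^*\times\mathcal Q_y$, in such a way that
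\[d(x,\gamma y)=d(z,wz').\]
There is $0<h'<h$ such that, uniformly for $x,y$ in a compact set, each of the following has at most $Ce^{h't}$ elements:
\begin{enumerate}
\item the set of $a\in A$ with $\ell(a)\le t$;
\item the set of points of $\mathcal P_x\cup\mathcal Q_y$ within distance $t$ of $o$;
\item the set of $\gamma$ with $d(x,\gamma y)\le t$ for which $[x,\gamma y]$ has no cut.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\eta_0,\dots,\eta_N$ be the cuts of $[x,\gamma y]$, in order. Put $z=\eta_0^{-1}x$, $a_i=\eta_{i-1}^{-1}\eta_i$ and $z'=\eta_N^{-1}\gamma y$. By Lemma \ref{nice}, a factorization of some $a_i$ would produce another cut, as would $z\in\cS^{-1}\bP$ or $z'\in\cS\bF$. So $a_i\in A$, $z\in\mathcal P_x$ and $z'\in\mathcal Q_y$.

Conversely, given $z\in\bP$, $z'\in\bF$ and letters $a_1,\dots,a_N$, the partial products $a_1\cdots a_i$ are cuts of $[z,a_1\cdots a_Nz']$. There is no other cut between them, as the $a_i$ are letters. There is none before them if $z\in\mathcal P_x$, and none after them if $z'\in\mathcal Q_y$. This proves freeness and the bijection.

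By (F1) there is an open neighborhood $\cV$ of $v_0$ such that $c_v(\pm t)\in\Omega^\pm_{\a/2}$ for $v\in\cV$ and $t\ge R+1$. If a segment has a tangent vector in $\eta\cV$ at distance at least $R+1$ from both ends, then $\eta$ is a cut. Fix $z_0\in\bP$ and $z_0'\in\bF$. All cuts of the segments
\[[z_0,az_0']\quad(a\in A),\qquad [z,z_0']\quad(z\in\mathcal P_x),\qquad [z_0,z']\quad(z'\in\mathcal Q_y)\]
lie within a bounded distance of an end. So Lemma \ref{avoid} gives (1), (2) and (3).
\end{proof}

We identify elements of $A^*$ with words, and write $|w|$ for the number of letters. Note that $\ell(w)\ge|w|$. Let $\Lambda^+\subset\pX$ be the compact set of limits of sequences $w_no$ with $|w_n|\to\infty$. Define $\Lambda^-$ in the same way from $w_n^{-1}o$. Then $w\Lambda^+\subset\Lambda^+$ and $w^{-1}\Lambda^-\subset\Lambda^-$ for $w\in\cS$.

\begin{lemma}\label{interior}
The sets $\Lambda^\pm$ have nonempty interior in $\pX$.
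\end{lemma}
\begin{proof}
If $v\in\cV$ has dense forward orbit modulo $\Gamma$, then long segments of $c_v$ have the cut $1$ followed by arbitrarily many other cuts. So $c_v(+\infty)\in\Lambda^+$. Such $v$ are dense in $\cV$ by (F4), so $\Lambda^+$ contains $c_v(+\infty)$ for every $v\in\cV$.
\end{proof}

\subsection{Contraction and cross ratios}
For $w\in\cS$ and $x,y\in B$ define a bilinear form and its largest operator norm by
\[K_w(x,y)=\partial_x\partial_y\,d(x,wy),\qquad\tau(w)=\sup_{B\times B}|K_w|.\]
For the empty word put $\tau=1$.

\begin{lemma}\label{contract}
There is $\kappa\ge1$ such that the following holds for $a\in A$ and $z'\in\Omega^+$. The map $f=\chi(a^{-1}\,\cdot\,,z'):B\to B$ and the form $K_a$ satisfy
\[e^{-\kappa\ell(a)}|e|\le|Df\,e|\le\theta|e|,\qquad e^{-\kappa\ell(a)}\le|K_a|\le\theta .\]
\end{lemma}
\begin{proof}
The geodesics involved are almost perpendicular to the discs. So, up to a factor $2$, the map $Df$ sends the value at $a^{-1}B$ of a perpendicular Jacobi field vanishing at $z'$ to its value at $B$. Up to a similar factor, $K_a$ sends the initial value of a perpendicular Jacobi field vanishing at $ay$ to its derivative at $ay$. The upper bounds follow from Lemma \ref{jacobi}(1) and (F1), for $R$ large. The lower bounds follow from (F1) and Gronwall's inequality.
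\end{proof}

A segment from $B\cup\Omega^-$ to $w(B\cup\Omega^+)$ crosses the translates of $B$ by all initial subwords of $w$, in order. Composing the maps of Lemma \ref{contract}, we get
\begin{equation}\label{e:diam}
\operatorname{diam}\chi\big(w^{-1}(B\cup\Omega^-),z'\big)\le\theta^{|w|}\qquad(w\in\cS,\ z'\in\Omega^+).
\end{equation}
This extends to the closures of the cones. The derivative of $d(x,wy)$ in $y$ depends only on the direction of the geodesic at $wy$. Hence, for $u,w\in\cS$,
\begin{equation}\label{e:chainrule}
K_{uw}(x,y)=K_w(f(x),y)\big(Df(x)\,\cdot\,,\,\cdot\,\big),\qquad f=\chi(u^{-1}\,\cdot\,,wy).
\end{equation}
With its mirror image, this gives
\begin{equation}\label{e:tau}
\tau(aw)\le\theta\tau(w),\qquad\tau(wa)\le\theta\tau(w)\qquad(a\in A,\ w\in A^*).
\end{equation}
We also note that
\begin{equation}\label{e:add}
|d(z,z')-d(z,o)-d(o,z')|\le1/4\qquad(z\in B\cup\Omega^-,\ z'\in B\cup\Omega^+).
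\end{equation}

For $w\in\cS$, the \emph{crossing pair} of $(z,z')$ is the pair $(x,y)\in B\times B$ such that $[z,wz']$ passes through $x$ and $wy$. Put
\[\Delta_w(z_1,z_2;z_1',z_2')=d(z_1,wz_1')-d(z_2,wz_1')-d(z_1,wz_2')+d(z_2,wz_2').\]
When all four points are in $B$, this is an integral of $K_w$ over a rectangle:
\begin{multline}\label{e:rect}
\Delta_w(x,\tilde x;y,\tilde y)\\
=\int_0^1\!\!\int_0^1K_w\big(x+\sigma(\tilde x-x),\,y+\sigma'(\tilde y-y)\big)(\tilde x-x,\tilde y-y)\,d\sigma\,d\sigma'.
\end{multline}

\begin{lemma}\label{sandwich}
Let $z_i\in B\cup\Omega^-$ and $z_j'\in B\cup\Omega^+$. If $w\in\cS$ and $(x_{ij},y_{ij})$ is the crossing pair of $(z_i,z_j')$, then
\[\Delta_w(x_{11},x_{22};y_{11},y_{22})\le\Delta_w(z_1,z_2;z_1',z_2')\le\Delta_w(x_{12},x_{21};y_{21},y_{12}).\]
For all $w\in A^*$ we have $|\Delta_w(z_1,z_2;z_1',z_2')|\le\tau(w)$.
\end{lemma}
\begin{proof}
We have $d(z_i,wz_j')\le d(z_i,x)+d(x,wy)+d(y,z_j')$, with equality at the crossing pair. For the upper bound, use $(x_{12},y_{21})$ when $i=j=1$ and $(x_{21},y_{12})$ when $i=j=2$. Use equality for the other two distances; then all terms containing $z_i$ or $z_j'$ cancel. The lower bound is symmetric. The last assertion follows from \eqref{e:rect}, or from \eqref{e:add} if $w$ is empty.
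\end{proof}

\section{Distortion of the mixed Hessian}
Fix an integer $r\ge2$. For $w\in\cS$, let $\mathcal A(w)\subset B\times B$ be the compact set of crossing pairs of points of $\Lambda^-\times\Lambda^+$. Put
\[T(w)=\max_{i\le r}\,\sup_{B\times B}|D^iK_w|,\qquad\cJ(w)=\max_{i\le r-1}\,\sup_{\mathcal A(w)}|D^iK_w|.\]

\subsection{Extending a word}
\begin{lemma}\label{LY}
There are $\rho\in(0,1)$ and $C_r$, depending on $r$ but not on $m$, with the following property. Given letters $a_1,\dots,a_N$, put $g_j=\sum_{l=1}^N\rho^{|l-j|}\ell(a_l)$. Let $m\ge1$ and $m\le j<k\le N-m$, and write
\[u=a_{j-m+1}\cdots a_j,\qquad w=a_{j+1}\cdots a_k,\qquad u'=a_{k+1}\cdots a_{k+m}.\]
Then
\[T(uwu')\le C_r(g_j+g_k)^{C_r}\big(\cJ(w)+e^{-rm}T(w)\big).\]
\end{lemma}
\begin{proof}
Constants in this proof depend on $r$. For $\gamma,\eta\in\cS$ put
\[\chi_{\gamma,\eta}(x,y)=\chi(\gamma^{-1}x,\eta y),\qquad x,y\in B.\]
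Implicit differentiation, with \eqref{e:convex} and Lemma \ref{poly}, gives
\[\|\chi_{\gamma,\eta}\|_{C^{4r}}\le C(\ell(\gamma)+\ell(\eta))^C.\]
Suppose that $\gamma$ and $\eta$ are subwords that end at $a_j$ and start at $a_{j+1}$ respectively. Let $\chi_n$ be the map obtained by keeping only the $n$ letters of each that are nearest to the junction, or all the letters if there are fewer. By \eqref{e:diam}, $\|\chi_{n+1}-\chi_n\|_{C^0}\le2\theta^n$. By \eqref{e:interp},
\[\|\chi_{n+1}-\chi_n\|_{C^{2r}}\le C\theta^{n/2}(\rho^{-n-1}g_j)^{C'},\]
with $C,C'$ independent of $\rho$. Choose $\rho$ so that $\rho^{-C'}\theta^{1/2}<1$. Summing over $n$ gives
\begin{equation}\label{e:weighted}
\|\chi_{\gamma,\eta}\|_{C^{2r}}\le Cg_j^{C}.
\end{equation}

Put $G=g_j+g_k$ and $F=(\chi_{u,wu'},\chi_{uw,u'}):B\times B\to B\times B$. By \eqref{e:chainrule} and its mirror image,
\[K_{uwu'}=(K_w\circ F)(M_1\,\cdot\,,M_2\,\cdot\,),\]
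where $M_1=\partial_x\chi_{u,wu'}$ and $M_2(x,y)=(\partial_y\chi_{w,u'})(\chi_{u,wu'}(x,y),y)$. By \eqref{e:weighted}, both have $C^r$ norm at most $CG^C$.

By \eqref{e:diam} the image of $F$ has diameter at most $4\theta^m$. So \eqref{e:weighted} and \eqref{e:interp}, applied to $F$ minus a constant, give
\[\|DF\|_{C^{r-1}}\le CG^C\theta^{m/2}.\]
The image of $F$ meets $\mathcal A(w)$, because $F(\mathcal A(uwu'))\subset\mathcal A(w)$. Taylor's formula therefore gives, on this image,
\[|D^iK_w|\le C\big(\cJ(w)+\theta^{m(r-i)}T(w)\big)\qquad(0\le i\le r).\]
By the chain rule,
\[\|K_w\circ F\|_{C^r}\le C\sum_{i=0}^r\big(\cJ(w)+\theta^{m(r-i)}T(w)\big)(G^C\theta^{m/2})^i.\]
Since $\theta^{m(r-i)+mi/2}\le\theta^{mr/2}\le e^{-rm}$, the lemma follows.
\end{proof}

\subsection{Rich words}
Fix also $m\ge1$. Call $w\in\cS$ \emph{rich} if $\cJ(w)\ge e^{-rm}T(w)$, and \emph{poor} otherwise.

\begin{lemma}\label{rich}
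There are integers $n_0,m'$, a constant $c_2\in(0,1)$ and a finite set $U\subset A^{m'}$ with the following property. For each rich word $w$ with $|w|\ge n_0$ there are $u_1,u_2,u_1',u_2'\in U$ such that, for all $z_i\in u_i^{-1}\Omega^-$ and $z_i'\in u_i'\Omega^+$,
\begin{enumerate}
\item $|K_w|\ge c_2T(w)$ at the crossing pair of $(z_1,z_1')$;
\item $|\Delta_w(z_1,z_2;z_1',z_2')|\ge c_2T(w)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Both properties persist if we lengthen $u_i$ on the left or $u_i'$ on the right. So it suffices to find a finite set $U\subset\cS$. Suppose that there is none, and exhaust $\cS$ by finite sets $U_n$. Then there are rich words $w_n$ with $|w_n|\ge n$ for which the conclusion fails with $U=U_n$ and $c_2=1/n$. Passing to a subsequence,
\[K_{w_n}/T(w_n)\to K\ \text{ in }C^{r-1},\qquad w_no\to\zeta^+,\qquad w_n^{-1}o\to\zeta^-.\]
Put $E^-=\chi(\Lambda^-,\zeta^+)$ and $E^+=\chi(\zeta^-,\Lambda^+)$. By \eqref{e:diam} and the continuity of $\chi$, every limit of points of $\mathcal A(w_n)$ lies in $E^-\times E^+$. Since the $w_n$ are rich, the $(r-1)$-jet of $K$ is nonzero at some point of $E^-\times E^+$.

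We claim that $E^-$ is the closure of its interior. Let $O\subset\Lambda^-$ be a nonempty open subset of $\pX$, given by Lemma \ref{interior}, and let $u\in\cS$. By Lemma \ref{cross}, $\chi(u^{-1}O,\zeta^+)$ is the set of interior points $x$ of $B$ for which the ray with initial vector $-V_{\zeta^+}(x)$ ends in $u^{-1}O$. This is a nonempty open subset of $E^-$. It lies within $\theta^{|u|}$ of $\chi(u^{-1}o,\zeta^+)$. The claim follows from the definition of $\Lambda^-$, and the same holds for $E^+$.

Hence $K(x_1,y_1)\ne0$ at some interior point of $E^-\times E^+$. Choose $(x_2,y_2)\in E^-\times E^+$ nearby, so that the integral of $K$ over the rectangle determined by $x_1,x_2,y_1,y_2$, as in \eqref{e:rect}, is nonzero. Given $\e>0$, choose words $u_i,u_i'$ with many letters such that $\chi(u_i^{-1}o,\zeta^+)$ is within $\e$ of $x_i$ and $\chi(\zeta^-,u_i'o)$ is within $\e$ of $y_i$. By \eqref{e:diam}, for large $n$ the crossing pair for $w_n$ of any $(z_i,z_j')\in u_i^{-1}\Omega^-\times u_j'\Omega^+$ is within $C\e$ of $(x_i,y_j)$.

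Fix $\e$ small. Then (1) holds for all large $n$ with a constant independent of $n$. So does (2), by Lemma \ref{sandwich} and \eqref{e:rect}. This is a contradiction.
\end{proof}

We fix one choice of the four words for each such $w$.

\section{Good subwords at every scale}
\subsection{Random words}
Put $Z_n(\sigma)=\sum_{w\in A^n}e^{-\sigma\ell(w)}$. For $h'<\sigma\le h+1$ this is finite by Proposition \ref{coding}, and \eqref{e:add} gives
\[C^{-1}Z_nZ_{n'}\le Z_{n+n'}\le CZ_nZ_{n'}.\]
For $\sigma>h$ we have $\sum_nZ_n(\sigma)\le\sum_{\gamma\in\Gamma}e^{-\sigma\ell(\gamma)}<\infty$. The left inequality then forces $Z_n(\sigma)\le C$. Letting $\sigma$ decrease to $h$, we get
\begin{equation}\label{e:Z}
Z_n(h)\le C,\qquad Z_n(\sigma)\le Ce^{-(\sigma-h)n}\quad(\sigma\ge h).
\end{equation}

Fix $z\in\bP$, $z'\in\bF$ and $N$. Put $\Phi(w)=d(z,wz')$ for $w\in A^*$. Let $a_1\cdots a_N$ be a random word with law $\PP$ proportional to $e^{-h\Phi}$ on $A^N$. All constants in this section and the next are independent of $z$, $z'$ and $N$. We say that an event is \emph{typical} if its probability is at least $1-Ce^{-cN}$.

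By \eqref{e:add}, conditionally on any letters outside a block of $n$ consecutive positions, the probability that the block spells $u$ lies between
\begin{equation}\label{e:cond}
C^{-1}e^{-h\ell(u)}/Z_n(h)\qquad\text{and}\qquad Ce^{-h\ell(u)}/Z_n(h).
\end{equation}
Write $\ell_i=\ell(a_i)$, and $\len E=\sum_{i\in E}\ell_i$ for a set $E$ of positions.

\begin{lemma}\label{lengths}
There is $L_0\ge1$ such that, typically,
\begin{equation}\label{e:lengths}
\sum_{i:\,\ell_i>L_0}\ell_i\le\frac N{200\kappa},\qquad\text{and hence}\qquad\sum_i\ell_i\le2L_0N .
\end{equation}
\end{lemma}
\begin{proof}
Let $\sigma=(h-h')/2$. By \eqref{e:cond} and Proposition \ref{coding}, the conditional expectation of $\exp(\sigma\ell_i\mathbf 1_{\ell_i>L_0})$ given the preceding letters tends uniformly to $1$ as $L_0\to\infty$. Apply Markov's inequality to the product.
\end{proof}

Let $U\subset A^{m'}$ be finite. A \emph{forward strategy} is a rule that, at each position $k\le N-m'$ and as a function of $a_1,\dots,a_k$, either passes or guesses a word of $U$ for the next $m'$ letters. A \emph{backward strategy} is the mirror notion.

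\begin{lemma}\label{guess}
There is $q=q(U)>0$ with the following property. For any strategy and any $\vartheta>0$, typically the number of correct guesses is at least $q$ times the number of guesses, minus $\vartheta N$. The constants depend only on $U$ and $\vartheta$.
\end{lemma}
\begin{proof}
By \eqref{e:cond}, each guess is correct with conditional probability at least some $q>0$. For $k$ in a fixed residue class modulo $m'$, the indicators of a correct guess minus their conditional expectations are bounded martingale differences. Apply Azuma's inequality to each class.
\end{proof}

\subsection{Large deviations for good subwords}
\begin{definition}
Given a finite set $U\subset A^{m'}$ and $c_1>0$, a word $w\in\cS$ is \emph{$\e$-good} if $\tau(w)\le\e$ and there are $u_1,u_2,u_1',u_2'\in U$ such that
\[|\Delta_w(z_1,z_2;z_1',z_2')|\ge c_1\e\qquad\text{for all }z_i\in u_i^{-1}\Omega^-,\ z_i'\in u_i'\Omega^+.\]
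\end{definition}
By Lemma \ref{sandwich}, such a word has $c_1\e\le\tau(w)\le\e$.

\begin{proposition}\label{key}
There are $U$, $c_1$, $\e_*\in(0,1/3)$ and $C,c>0$ with the following property. Let $\e\le\e_*$ and $N\ge C\log(1/\e)$. With probability at least $1-Ce^{-cN}$, there are at least $cN$ positions $k\le3N/4$ such that $a_{j+1}\cdots a_k$ is $\e$-good for some $j\ge N/4$.
\end{proposition}
\begin{proof}
Put $c_0=1/(25(11+6\kappa L_0))$. We choose the other constants in this order: $r$; then $m$; then $n_0,U,c_2$ from Lemma \ref{rich}; then an integer $\nu_0\ge\max\{4,\log(1/c_2)\}$; then $L_1$; and finally $\e_*$. Put
\[n_1=\max\{2n_0,4m(\nu_0+1)\},\qquad\e'=c_2e^{-\kappa L_1}\e .\]
We may assume that $N$ is large and that \eqref{e:lengths} holds.

\smallskip\noindent\emph{Step 1. Windows.}
The \emph{window} $(j,k)$ is the subword $w=a_{j+1}\cdots a_k$ together with its position. Let the segment $[z,a_1\cdots a_Nz']$ cross $a_1\cdots a_jB$ at $a_1\cdots a_jx_j$. Put
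\[p(j,k)=|K_w(x_j,x_k)|,\qquad p(j,j)=1,\qquad Y(j,k)=\log\frac{T(w)}{p(j,k)}\ge0 .\]
By Lemma \ref{contract} and \eqref{e:chainrule},
\begin{equation}\label{e:p}
e^{-\kappa\ell_j}\le\frac{p(j-1,k)}{p(j,k)}\le\theta,\qquad e^{-\kappa\ell_{k+1}}\le\frac{p(j,k+1)}{p(j,k)}\le\theta .
\end{equation}
Use Lemmas \ref{poly} and \ref{LY}, and bound each logarithm by a linear function with small slope. We get $C_r'$, independent of $m$, such that
\begin{equation}\label{e:apriori}
Y(j,k)\le(\kappa+1)\len(j,k]+C_r'
\end{equation}
and
\begin{multline}\label{e:drift}
Y(j-m,k+m)\le Y(j,k)+\kappa\len(j-m,j]+\kappa\len(k,k+m]\\
+(1-\rho)(g_j+g_k)+C_r'-rm\,\mathbf 1_{\{w\text{ is poor}\}}.
\end{multline}
Call the window a \emph{reset} if $w$ is rich, $|w|\ge n_0$, and $w$ is immediately preceded by its word $u_1$ and followed by its word $u_1'$ from Lemma \ref{rich}. At a reset we have $Y\le\log(1/c_2)$.

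\smallskip\noindent\emph{Step 2. Windows at the prescribed scale.}
Let $I=[N/4,N/2]\cap\ZZ$, so that $\#I\ge N/5$. For $j\in I$ let $k(j)$ be the least $k$ with $p(j,k)\le\e'$. By \eqref{e:p} and the lower bound on $N$, the function $k(j)$ is nondecreasing and at most $3N/4$. If $k(j)=k$, then $e^{-\kappa\ell_k}\e'<p(j,k)\le\e'$. By \eqref{e:p}, at most $2\kappa\ell_k$ values of $j$ satisfy this. So, for every set $E$ of positions,
\begin{equation}\label{e:fibre}
\#\{j\in I:k(j)\in E\}\le2\kappa L_0\#E+N/100 .
\end{equation}

Call $j$ \emph{short} if $k(j)-j<n_1$. In that case $\len(j,j+n_1]\ge\kappa^{-1}\log(1/\e')$. By \eqref{e:lengths}, at most $N/100$ indices are short if $\e_*$ is small enough.

For the other $j\in I$, put
\[W_i(j)=(j+im,\,k(j)-im),\qquad0\le i\le i_*(j):=\Big\lfloor\frac{k(j)-j}{4m}\Big\rfloor .\]
These windows have at least $n_0$ letters, and $i_*(j)>\nu_0$. Let $\nu(j)$ be the least $i\ge1$ for which $W_i(j)$ is a reset, or $i_*(j)$ if there is none. Call $j$ \emph{bad} if $\nu(j)>\nu_0$. In Steps 3 and 4 we show that, typically, fewer than $N/20$ indices are bad.

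\smallskip\noindent\emph{Step 3. Many bad indices give many rich windows and no reset.}
Suppose that at least $N/20$ indices are bad. To each of them attach a left interval $[j,j+5m\nu(j)]$ and a right interval $[k(j)-m\nu(j),k(j)]$. Go through the bad indices in order of decreasing $\nu$. Select an index if its left interval misses all left intervals already selected and its right interval misses all right intervals already selected. Let $V$ be the sum of $\nu(j)$ over the selected $j$.

For every bad $j'$ there is a selected $j$ with $|j'-j|\le5m\nu(j)$ or $|k(j')-k(j)|\le m\nu(j)$. By \eqref{e:fibre},
\[N/20\le11mV+6\kappa L_0mV+N/100,\qquad\text{so}\qquad mV\ge c_0N.\]

Consider the $V$ windows $W_i(j)$, for $j$ selected and $1\le i\le\nu(j)$. Their left ends are distinct, and so are their right ends. For each selected $j$, sum \eqref{e:drift} from $W_{\nu(j)}(j)$ out to $W_0(j)$, and use $Y(W_0(j))\ge0$. If the innermost window is a reset, its value of $Y$ is at most $\log(1/c_2)\le\nu(j)$. If not, then $\nu(j)=i_*(j)$, so the window lies in the left interval of $j$, and we use \eqref{e:apriori}.

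Now sum over the selected $j$. The intervals on each side are disjoint, and $(1-\rho)\sum_jg_j\le2\sum_i\ell_i$. Therefore
\[rm\,\#\{\text{poor windows}\}\le(3\kappa+5)\sum_i\ell_i+(2C_r'+1)V.\]
By \eqref{e:lengths} and $N\le mV/c_0$,
\[\#\{\text{poor windows}\}\le\Big(\frac{2L_0(3\kappa+5)}{c_0r}+\frac{2C_r'+1}{rm}\Big)V .\]
Choose $r$ so that the first fraction is at most $1/8$, and then $m$ so that the second is at most $1/8$. At most $V/\nu_0\le V/4$ of our windows have $i=\nu(j)$. So the family
\begin{equation}\label{e:family}
\{W_i(j):j\text{ selected},\ 1\le i<\nu(j)\}
\end{equation}
contains at least $V/2\ge c_0N/(2m)$ rich windows, and no reset.

\smallskip\noindent\emph{Step 4. This is unlikely.}
First fix a nonrandom family of windows in $[N/4,3N/4]$, each with at least $n_0$ letters, with distinct left ends and distinct right ends. Let $n$ be the number of its rich windows. Consider two strategies.
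\begin{itemize}
\item Forward: at the right end of each rich window of the family, guess its word $u_1'$.
\item Backward: at the left end of each rich window of the family that is followed by its word $u_1'$, guess its word $u_1$.
\end{itemize}
Each uses only letters on the permitted side. The guesses of the second correspond to the correct guesses of the first, and the correct guesses of the second are the resets. By Lemma \ref{guess}, typically there are at least $q^2n-2\vartheta N$ resets. Take $\vartheta=q^2c_0/(8m)$. The probability that $n\ge c_0N/(2m)$ and there is no reset is then at most $Ce^{-c_3N}$, where $c_3>0$ does not depend on the family or on $\nu_0$.

The family \eqref{e:family} is determined by the three sets $\{j\}$, $\{j+m\nu(j)\}$ and $\{k(j)\}$, with $j$ selected, because their elements correspond in increasing order. Each is a subset of $[0,N]$ with at most $(N+1)/\nu_0$ elements. Choose $\nu_0$ so large that there are at most $e^{c_3N/2}$ such triples for large $N$. A union bound shows that, typically, fewer than $N/20$ indices are bad.

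\smallskip\noindent\emph{Step 5. Conclusion.}
Discard the short and the bad indices. Discard also those $j$ for which $\len(j,j+m\nu_0]$ or $\len(k(j)-m\nu_0,k(j)]$ exceeds $L_1/2$. By \eqref{e:lengths} and \eqref{e:fibre}, the number of the latter is at most
\[(1+2\kappa L_0)\frac{4L_0m\nu_0N}{L_1}+\frac N{100}\le\frac N{50}\]
for $L_1$ large. At least $N/10$ indices remain.

For each remaining $j$, the window $W=W_{\nu(j)}(j)$ is a reset. By \eqref{e:p} and the definition of $k(j)$,
\[\e'<p(W)\le e^{\kappa L_1}\e'=c_2\e .\]
Its word $w$ thus satisfies $\tau(w)\le T(w)\le p(W)/c_2\le\e$ and $T(w)>\e'$. By Lemma \ref{rich}(2), $w$ is $\e$-good with $c_1=c_2^2e^{-\kappa L_1}$.

A given window arises from at most $\nu_0$ indices $j$. By \eqref{e:p}, at most $\kappa L_1+1$ of these windows share a right end. So there are at least $cN$ distinct right ends.
\end{proof}

\section{Cancellation}
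\begin{proposition}\label{cancel}
For every $\lambda_1>0$ there are $C,c>0$ such that, for all real $\lambda$ with $|\lambda|\ge\lambda_1$ and all $N$,
\[\big|\EE\,e^{i\lambda\Phi(a_1\cdots a_N)}\big|\le C(1+|\lambda|)^Ce^{-cN}.\]
\end{proposition}

We may assume that $\lambda>0$. Put $\e=\min\{\e_*,1/\lambda\}$. We may also assume that $N\ge C\log(1/\e)$ for a large $C$, since otherwise the bound is trivial.

\subsection{The majorant}
For $b\in A^{N-j}$ put
\[f_j(b)=\EE\big[e^{i\lambda(\Phi(a_1\cdots a_N)-\Phi(b))}\,\big|\,a_{j+1}\cdots a_N=b\big].\]
Thus $f_0=1$, and we must bound $|f_N|$. Let $\pi(u|b)$ be the conditional probability that the letters just before the final word $b$ spell $u$. For $n\le j$,
\begin{equation}\label{e:rec}
f_j(b)=\sum_{u\in A^n}\pi(u|b)\,e^{i\lambda(\Phi(ub)-\Phi(b))}f_{j-n}(ub).
\end{equation}
Suppose that $b,b'\in A^{N-j}$ both begin with $w$. By Lemma \ref{sandwich}, for every word $u$,
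\begin{equation}\label{e:osc}
|(\Phi(ub)-\Phi(b))-(\Phi(ub')-\Phi(b'))|\le\tau(w).
\end{equation}
It follows that $\pi(u|b')/\pi(u|b)$ lies between $e^{-2h\tau(w)}$ and $e^{2h\tau(w)}$.

Let $\omega\in(0,1/2)$, to be chosen below. Put $H_0=1$, and define recursively
\begin{gather*}
\overline H_j(b)^2=\sum_{a\in A}\pi(a|b)H_{j-1}(ab)^2,\qquad
\cD_j=\{b:|f_j(b)|^2\le(1-\omega)\overline H_j(b)^2\},\\
H_j^2=(1-\omega\mathbf 1_{\cD_j})\overline H_j^2 .
\end{gather*}
The sets $\cD_j$ are not random. By \eqref{e:rec} and the Cauchy--Schwarz inequality, $|f_j|\le H_j$ for all $j$. Hence
\begin{equation}\label{e:product}
|f_N|^2\le\EE\prod_{j=1}^N\big(1-\omega\mathbf 1_{\cD_j}(a_{j+1}\cdots a_N)\big).
\end{equation}

\begin{lemma}\label{lip}
Put $C_\lambda=4(\lambda+e^{2h})$. If $b,b'\in A^{N-j}$ both begin with $w$, then
\[|f_j(b)-f_j(b')|\le C_\lambda\tau(w)H_j(b).\]
\end{lemma}
\begin{proof}
We use induction on $j$; the case $j=0$ is trivial. Subtract the formulas \eqref{e:rec} for $b$ and $b'$, with $n=1$. By \eqref{e:osc} and $\tau\le1$, the change in the coefficients contributes at most $(\lambda+e^{2h})\tau(w)\overline H_j(b)$. By \eqref{e:tau} and the induction hypothesis, the change in $f_{j-1}$ contributes at most $e^{2h}\theta C_\lambda\tau(w)\overline H_j(b)$. Now use $e^{2h}\theta\le1/4$ and $\overline H_j\le\sqrt2H_j$.
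\end{proof}

\subsection{Damping on good words}
\begin{lemma}\label{damp}
There are $n$ and $\omega$, depending on $\lambda_1$ but not on $\lambda$, with the following property. Let $j\ge n$, and let $w$ be $\e$-good with $j+|w|+m'\le N$. Then for $l=1$ or $l=2$, every $b\in A^{N-j}$ that begins with $wu_l'$ lies in $\cD_j$.
\end{lemma}
\begin{proof}
Put $C_2=4(1+e^{2h})$ and $c_4=c_1\min\{1,\lambda_1\e_*\}$. Then $C_\lambda\tau(w)\le C_2$, and the cross ratios in the definition of an $\e$-good word satisfy
\begin{equation}\label{e:size}
c_4\le\lambda|\Delta_w|\le1 .
\end{equation}
Choose $n\ge m'$ with $8C_2\theta^n<c_4/2$. Lengthen $u_1,u_2$ on the left to $n$ letters by repeating a fixed letter. By \eqref{e:cond}, $\pi(u_i|b)\ge q_1$ for some $q_1=q_1(n,U)\in(0,1)$. Choose $\omega$ so small that $\vartheta:=(2n\omega/q_1)^{1/2}$ is less than $c_4/16$.

Suppose that, for both $l=1,2$, some $b_l\notin\cD_j$ begins with $wu_l'$. For $b\in\{b_1,b_2\}$ put
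\[\Sigma=\sum_{u\in A^n}\pi(u|b)H_{j-n}(ub)^2,\qquad \psi(u)=e^{i\lambda(\Phi(ub)-\Phi(b))}f_{j-n}(ub).\]
The recursion for $H$ gives $|f_j(b)|^2>(1-\omega)^n\Sigma\ge(1-n\omega)\Sigma>0$. Since $f_j(b)$ is the mean of $\psi$,
\begin{multline*}
\sum_u\pi(u|b)\Big(|\psi(u)-f_j(b)|^2+\big(H_{j-n}(ub)^2-|\psi(u)|^2\big)\Big)\\
=\Sigma-|f_j(b)|^2\le2n\omega|f_j(b)|^2 .
\end{multline*}
All terms on the left are nonnegative. For $i=1,2$ it follows that
\[|\psi(u_i)-f_j(b)|\le\vartheta|f_j(b)|,\qquad H_{j-n}(u_ib)\le2|f_{j-n}(u_ib)|.\]
By the first inequality, each of the four numbers
\[\lambda\Phi(u_ib_l)-\lambda\Phi(b_l)+\arg f_{j-n}(u_ib_l)-\arg f_j(b_l)\]
is within $2\vartheta$ of $2\pi\ZZ$. By the second, and by Lemma \ref{lip} applied to the common initial word $u_iw$, the arguments of $f_{j-n}(u_ib_1)$ and $f_{j-n}(u_ib_2)$ differ by at most $4C_2\theta^n$ modulo $2\pi$. Taking the alternating sum, we find that
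\[\lambda\big(\Phi(u_1b_1)-\Phi(u_2b_1)-\Phi(u_1b_2)+\Phi(u_2b_2)\big)\]
is within $8\vartheta+8C_2\theta^n<c_4$ of $2\pi\ZZ$. But this number is $\lambda\Delta_w(z_1,z_2;z_1',z_2')$, with $z_i=u_i^{-1}z$ and $z_l'=w^{-1}b_lz'\in u_l'\Omega^+$. This contradicts \eqref{e:size}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cancel}]
We use the following forward strategy. At a position $k\le3N/4$, look for the largest $j\ge N/4$ such that $w=a_{j+1}\cdots a_k$ is $\e$-good. If there is one, guess the word $u_l'$ that Lemma \ref{damp} provides for $j$ and $w$.

By Proposition \ref{key} and Lemma \ref{guess}, typically at least $cN$ guesses are correct. A correct guess implies $a_{j+1}\cdots a_N\in\cD_j$. By \eqref{e:tau}, each $j$ occurs for at most $1+\log(1/c_1)$ values of $k$. So typically at least $cN$ of the factors in \eqref{e:product} equal $1-\omega$. Hence $|f_N|^2\le Ce^{-cN}$.
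\end{proof}

\section{The Poincar\'e series and volume asymptotics}
Let $\mathcal F$ be a bounded fundamental domain for $\Gamma$. For $x,y\in\mathcal F$ and $\Re s>h$ put
\[P(s)=\sum_{\gamma\in\Gamma}e^{-sd(x,\gamma y)}.\]

\subsection{Analytic continuation}
\begin{proposition}\label{poincare}
There are $\delta_1\in(0,h)$ and $C$, independent of $x$ and $y$, such that $(s-h)P(s)$ extends holomorphically to a neighborhood of $\{\Re s\ge h-\delta_1\}$ and satisfies
\[|(s-h)P(s)|\le C(1+|s|)^C\]
on this half-plane.
\end{proposition}
\begin{proof}
For $z\in\bP$ and $z'\in\bF$ put
\[W_N(s)=\sum_{w\in A^N}e^{-s(d(z,wz')-d(z,o)-d(o,z'))},\qquad W=\sum_{N\ge0}W_N .\]
By Proposition \ref{coding},
\[P(s)=P_0(s)+\sum_{z\in\mathcal P_x}\sum_{z'\in\mathcal Q_y}e^{-s(d(z,o)+d(o,z'))}W(s),\]
where $P_0$ is the sum over the elements without a cut. The series $P_0$ and the series of coefficients of $W$ converge absolutely for $\Re s>h'$, uniformly in $x,y$. So it suffices to continue and bound $W$ near the line $\Re s=h$, uniformly in $z,z'$.

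\smallskip\noindent\emph{Near $s=h$.}
Let $\mathcal B$ be the Banach algebra of functions on $\bF$ with finite norm
\[\|f\|=\sup|f|+\sup_{w\in A^*}\theta^{-|w|}\sup_{\zeta,\zeta'\in\bF}|f(w\zeta)-f(w\zeta')|.\]
Put
\[G_{w,s}(\zeta)=e^{-s(d(o,w\zeta)-d(o,\zeta))},\qquad F_{z,s}(\zeta)=e^{-s(d(z,\zeta)-d(z,o)-d(o,\zeta))}.\]
By \eqref{e:add}, \eqref{e:tau} and Lemma \ref{sandwich}, we have $\|G_{w,s}\|\le Ce^{-\ell(w)\Re s}$ and $\|F_{z,s}\|\le C$ for bounded $s$. So
\[\cL_sf=\sum_{a\in A}G_{a,s}\cdot(f\circ a)\]
defines a holomorphic family of operators on $\mathcal B$ for $\Re s>h'$, and $W_N(s)=(\cL_s^NF_{z,s})(z')$.

Fix $\zeta_0\in\bF$. The operator $f\mapsto\sum_{w\in A^n}f(w\zeta_0)G_{w,s}$ is compact, being a norm convergent sum of operators of rank one. It differs from $\cL_s^n$ by at most $C\theta^nZ_n(\Re s)$ in norm. By \eqref{e:Z}, we can fix $n$ so that this is less than $1/2$ in a disc about $h$. Also $I-\cL_s^n$ is invertible for real $s>h$, again by \eqref{e:Z}. By the analytic Fredholm theorem,
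\[(I-\cL_s)^{-1}=(I+\dots+\cL_s^{n-1})(I-\cL_s^n)^{-1}\]
is meromorphic in the disc. Choose $\lambda_1>0$ so that the closed disc $\{|s-h|\le4\lambda_1\}$ lies in this one and contains no pole other than $h$.

Then $W$ is meromorphic there, and uniformly bounded on the boundary circle. By \eqref{e:Z}, $W(\sigma)\le C/(\sigma-h)$ for real $\sigma>h$ near $h$, so the pole is at most simple. By the maximum principle, $(s-h)W(s)$ is uniformly bounded in the disc.

\smallskip\noindent\emph{Away from $s=h$.}
By Proposition \ref{cancel} and \eqref{e:Z},
\[|W_N(h+i\lambda)|\le C(1+|\lambda|)^Ce^{-cN}\qquad(|\lambda|\ge\lambda_1).\]
In the strip $|\Re s-h|\le\lambda_1$ we have the trivial bound $|W_N|\le C^{N+1}$. For $|\lambda|\ge2\lambda_1$, apply the two-constants theorem in the left and right half-discs of radius $\lambda_1$ about $h+i\lambda$. The harmonic measure of the curved side, seen from $\sigma+i\lambda$, tends to $0$ as $\sigma\to h$, uniformly in $\lambda$. So there is $\delta_1\in(0,\lambda_1/2)$ such that
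\[|W_N(\sigma+i\lambda)|\le C(1+|\lambda|)^Ce^{-cN/2}\qquad(|\sigma-h|\le2\delta_1,\ |\lambda|\ge2\lambda_1).\]
Sum over $N$. Together with the bound in the disc, this covers the strip $|\Re s-h|\le2\delta_1$. To the right of the strip, $P$ is bounded.
\end{proof}

\subsection{Integration}
Fix a smooth function $\psi\ge0$ supported in $[-1,1]$ with integral $1$, and put $\widehat\psi(s)=\int e^{su}\psi(u)\,du$.

\begin{proof}[Proof of Theorem \ref{orbit}]
By invariance we may assume that $x,y\in\mathcal F$. Let $c(x,y)$ be the residue of $P$ at $h$; it is uniformly bounded. For $0<\e\le1$, Laplace inversion gives
\[\cN^\e_t:=\int\cN_{t+\e u}(x,y)\psi(u)\,du=\frac1{2\pi i}\int_{\Re s=h+1}P(s)\widehat\psi(\e s)e^{st}\,\frac{ds}s .\]
In vertical strips, $\widehat\psi(\e s)$ decays faster than any power of $1+\e|s|$. By Proposition \ref{poincare} we may move the contour to $\Re s=h-\delta_1$, and we get
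\[\cN_t^\e=c(x,y)\widehat\psi(\e h)\frac{e^{ht}}h+O\big(\e^{-C}e^{(h-\delta_1)t}\big).\]
Since $\cN^\e_{t-\e}\le\cN_t(x,y)\le\cN^\e_{t+\e}$ and $\widehat\psi(\e h)=1+O(\e)$,
\[\cN_t(x,y)=c(x,y)\frac{e^{ht}}h+O\big(\e e^{ht}+\e^{-C}e^{(h-\delta_1)t}\big).\]
Take $\e=e^{-\delta t}$ with $\delta=\delta_1/(C+1)$. Finally, $\cN_t(x,y)$ has exponential growth rate $h$ by (F4), so $c(x,y)>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{volume}]
We have $b_t(x)=\int_{\mathcal F}\cN_t(x,y)\,d\mathrm{Vol}(y)$. So the estimate for balls follows from Theorem \ref{orbit}, with
\begin{equation}\label{e:c}
c(x)=\int_{\mathcal F}c(x,y)\,d\mathrm{Vol}(y).
\end{equation}
By (F1), spheres of radius at least $1$ have bounded mean curvature, so $|\partial_ts_t(x)|\le Cs_t(x)$ for $t\ge1$. Hence
\[b_{t+\e}(x)-b_t(x)=\e s_t(x)(1+O(\e))\qquad(0<\e\le1).\]
Taking $\e=e^{-\delta t/2}$ gives the estimate for spheres, with $\delta/2$ in place of $\delta$.
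\end{proof}

\section{Smoothness of the Margulis function}
\begin{proof}[Proof of Theorem \ref{function}]
For $t\ge2$ consider the smooth function
\[F_t(x,y)=e^{-ht}\sum_{\gamma\in\Gamma}\psi\big(d(x,\gamma y)-t\big).\]
Theorem \ref{orbit} and integration by parts give
\[F_t(x,y)=\widehat\psi(h)c(x,y)+O(e^{-\delta t})\]
uniformly. Work in a product of two closed coordinate balls. There the sum has $O(e^{ht})$ nonzero terms, so $\|F_t\|_{C^{k}}\le C_kt^{C_k}$ for every $k$, by Lemma \ref{poly}. By \eqref{e:interp},
\[\|F_{t+1}-F_t\|_{C^k}\le C_k't^{C_k'}e^{-\delta t/2}.\]
This is summable over integers $t$, so $F_t$ converges in $C^k$ for every $k$. Since $\widehat\psi(h)>0$, the function $c(x,y)$ is $C^\infty$. By \eqref{e:c}, so is $c(x)$.
\end{proof}

\end{document}
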